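\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Aa}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Uu}{\mathcal{U}}
\newcommand{\Xx}{\mathcal{X}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\p}{\partial}
\newcommand{\si}{\sigma}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\ov}{\overline}

\begin{document}

\title{Non-K\"ahler Ricci solitons on toric four-manifolds}
\author{Claude}
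\date{Autonomous unpublished manuscript}

\begin{abstract}
A long-standing question asks whether a compact shrinking Ricci soliton of
dimension four must be Einstein or K\"ahler. We show that the answer is no.
The connected sum of any sufficiently large number of copies of
$S^2\times S^2$ carries a torus invariant shrinking soliton which is not
Einstein and has holonomy $SO(4)$.

We write the soliton equation on the orbit space and study the problem obtained
when the number of edges tends to infinity. An a priori estimate and a degree
count show that this limit problem has non-Einstein solutions. The degree
persists when the number of edges is large and finite.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A metric with an isometric action of $\T^2$ on a simply connected closed
four-manifold can be studied on the orbit space, which is a polygon. There are
two useful ways of putting coordinates on it.

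If the metric is K\"ahler, the moment map gives the polygon an affine structure
and the metric is encoded in one convex function. Abreu~\cite{Ab} developed this
description for orbifolds and conical singularities, where the cone angles are
read off from the behaviour of the function along the edges. He applied it to
extremal K\"ahler metrics and, after a conformal change, to self-dual Einstein
metrics which are no longer K\"ahler.

Without a K\"ahler structure one can use the conformal structure of the polygon
instead. It becomes the unit disc $D$, with marked boundary points as vertices.
We will work with metrics of the form
\begin{equation}\label{eq:metric}
g=e^{2\nu}|dz|^2+e^{\phi}\left(e^{u}dt_1^2+e^{-u}dt_2^2\right)
\quad\text{on } D\times\T^2 ,
\end{equation}
where $\nu,\phi,u$ are functions on $D$ and $\T^2=\R^2/2\pi\Z^2$. Divide $\p D$
into $2k$ arcs, and collapse the $t_1$-circle and the $t_2$-circle over alternate
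arcs. By~\cite{OR} the result is
$$
M_k=\#_{k-1}(S^2\times S^2).
$$

A metric $g$ is a {\bf shrinking Ricci soliton} if, after scaling,
\begin{equation}\label{eq:sol}
\Ric-\nabla^2w=g
\end{equation}
for some function $w$. These metrics shrink self-similarly under the Ricci flow,
and they are the basic models for its singularities. A compact one is Einstein
exactly when $w$ is constant, which is always the case in dimensions two and
three (see~\cite{Iv}). To our knowledge, the only compact non-Einstein examples
known in dimension four are the toric K\"ahler solitons of
Koiso--Cao~\cite{Ko,Ca1} and Wang--Zhu~\cite{WZ}, on the projective plane blown
up at one and two points. Whether non-K\"ahler ones exist is a well-known
problem, see for instance~\cite{Ca2}. Our main result solves it.

\begin{theorem}\label{thm1}
There are $k_0$ and $c>0$ such that, for every $k\ge k_0$, the manifold $M_k$
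has a smooth $\T^2$-invariant solution $(g,w)$ of~\eqref{eq:sol} with
$$
c\le\max w-\min w\le c^{-1}.
$$
\end{theorem}

\begin{corollary}\label{cor1}
Infinitely many homotopy types of closed simply connected four-manifolds carry
shrinking Ricci solitons which are not Einstein and have holonomy $SO(4)$.
\end{corollary}

Einstein metrics on $M_k$ were found recently by Ozuch~\cite{Oz},
Broder--Lafuente~\cite{BL} and Chu--Stern~\cite{CS}. Li--Sun~\cite{LS2} construct
toric Einstein metrics on many further manifolds. Ozuch shows that, as
$k\to\infty$, his metrics collapse to a disc with singular boundary, and that at
the scale of their curvature they converge to the periodic Ricci-flat metric of
Myers and Korotkin--Nicolai~\cite{My,KN} (see also~\cite{KRWY}). Our solitons
follow the same two-scale picture. As in~\cite{LS1}, conical singularities are
removed by adjusting the lengths of the edges with a fixed point argument.

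What is new is the limit space. The limit problem is~\eqref{eq:sol} for a
metric~\eqref{eq:metric} with $u=0$ which has a Kasner singularity of exponents
$(\frac23,\frac23,-\frac13)$ along $\p D$. We call its solutions
{\bf Kasner solitons} (Definition~\ref{def:kas}). There is one Einstein
solution, which is explicit and rotationally symmetric.

\begin{theorem}\label{thm2}
There is a Kasner soliton on which $w$ is not constant.
\end{theorem}

Two facts lead to Theorem~\ref{thm2}. The first is that the Laplacian of the
Einstein solution has a positive eigenvalue below $2$. This threshold is familiar
from the second variation of Perelman's entropy~\cite{CHI}. The Page metric,
which lives on the same manifold as the Koiso--Cao soliton, has such an
eigenvalue too~\cite{HM}. The second fact is that the space of Kasner solitons is
compact, and remains so along a deformation to the Einstein equation. The reason
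is that the boundary condition forces the tori near $\p D$ to have area roughly
$e^{-w/3}$, which is incompatible with a large diameter. It follows that the
non-Einstein solutions with a reflection symmetry have total degree $\pm2$. The
passage to finite $k$ uses only this degree, so no nondegeneracy of these
solutions is needed. The proof gives no explicit value of $k_0$.

Section~\ref{sec:toric} contains the reduced equations and a criterion for a
solution to be smooth on $M_k$. Theorem~\ref{thm2} is proved in
Section~\ref{sec:kasner}. Theorem~\ref{thm1} and Corollary~\ref{cor1} are proved
in Section~\ref{sec:sums}.

\section{Toric solitons}\label{sec:toric}

In this section we collect some linear facts, reduce~\eqref{eq:sol} to a system
on the disc, and describe when a solution compactifies.

\subsection{Preliminaries on the disc}\label{ssec:prelim}

Write $z=re^{i\theta}$ and $\de=(1-r^2)/(1+r^2)$. Unless stated otherwise,
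$\nabla$, $\dv$, $\Delta$ and integrals are Euclidean. We write $a\asymp b$ when
$a/b$ lies between two positive constants, and $L^q_\de$ for $L^q$ with weight
$\de$. Let $\Gg$ be the Dirichlet Green operator of $-\Delta$ and $\Pp$ the
Poisson extension. A function on $D$ is {\bf even} if it is invariant under
$z\mapsto\bar z$.

\smallskip
(L1) Identify $D$ conformally with the hemisphere $S^3/S^1$. The orbits have
length $2\pi\de$. If $\si/\de$ is continuous and positive on $\ov D$, then
$\dv(\si\nabla\,\cdot)$ corresponds to the uniformly elliptic operator
$\dv((\si/\de)\nabla\,\cdot)$ on invariant functions on $S^3$. For $1<q<\infty$
this is an isomorphism from $W^{1,q}(S^3)/\R$ onto the elements of
$W^{-1,q}(S^3)$ with integral zero. The bounds are uniform when $\si/\de$ varies
in a compact set of positive continuous functions. We always solve such
equations in this sense. For $q>3$ the solutions are H\"older continuous.

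\smallskip
(L2) $\Gg$ is compact from $L^2_\de$, and from $\{\psi:\de\psi\in L^4_\de\}$,
to the continuous functions on $\ov D$ vanishing on $\p D$. Indeed, its kernel
satisfies $G(p,q)\le C\log(1+\de(q)/|p-q|)$. So $G(p,\cdot)\de^{-1/2}$ is bounded
in $L^3$ and $G(p,\cdot)\de^{-5/4}$ is bounded in $L^{3/2}$. Hence they depend
continuously on $p\in\ov D$ in $L^2$ and $L^{4/3}$ respectively. Also $\Gg\dv$ is
bounded from $L^\infty$ to $W^{1,4}_0\subset C^0(\ov D)$.

\smallskip
We will use the fixed point index for compact maps of closed convex sets in
Banach spaces, with its usual properties~\cite{GD}.

\subsection{The reduced equations}\label{ssec:red}

For $\tau\in[0,1]$ put
$$
U=\tau w+(1-\tau)e^{w-1},\qquad
\Lambda=\frac{dU}{dw}=\tau+(1-\tau)e^{w-1}.
$$
Thus $U-\Lambda=\tau(w-1)$. We consider the equation
$\Ric-\nabla^2w=\Lambda g$, which is~\eqref{eq:sol} when $\tau=1$. Replace
$\phi$ and $\nu$ by the unknowns
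$$
\si=e^{s},\quad s=\phi+w,\qquad f=\nu+\tfrac14s+\tfrac12w ,
$$
and set $m=2\si e^{2\nu}=2\si^{1/2}e^{2f-w}$. The system to be solved is
\begin{equation}\label{eq:sys}
\begin{aligned}
-\Delta\si&=mU, & -\dv(\si\nabla w)&=\tau m(w-1),\\
\dv(\si\nabla u)&=0, & -4\Delta f&=mU/\si+|\nabla w|^2+|\nabla u|^2 .
\end{aligned}
\end{equation}
It is conformally invariant, with $f$ transforming like $\nu$. It is also
invariant under the scaling $(\si,f)\mapsto(a\si,f+\frac14\log a)$. To a solution
we attach the quadratic differential $Q\,dz^2$, where
$$
Q=\si_{zz}-2f_z\si_z+\tfrac12\si(w_z^2+u_z^2)
=\si\left(s_{zz}-2\nu_zs_z+\tfrac12\phi_z^2+\tfrac12u_z^2\right).
$$
Let $g_D=e^{2\nu}|dz|^2$, let $K$ be its curvature, and let
$L=\si^{-1}e^{-2\nu}\dv(\si\nabla\,\cdot)$. On invariant functions, $L$ is the
drift Laplacian $\Delta_g+g(\nabla w,\nabla\,\cdot)$.

\begin{prop}\label{prop:red}
For a solution of~\eqref{eq:sys}, $Q$ is holomorphic. If $Q=0$, then
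$\Ric-\nabla^2w=\Lambda g$.
\end{prop}

\begin{proof}
For any function $\psi$ one has
$2\p_{\bar z}(\si\psi_z^2)=\psi_z\dv(\si\nabla\psi)-\frac12\si_z|\nabla\psi|^2$.
Hence
$$
4Q_{\bar z}=-(mU)_z+mU\left(\tfrac12s_z+2f_z\right)-m(U-\Lambda)w_z=0 .
$$
By the formulas for a doubly warped product, $\Ric-\nabla^2w$ has no mixed
components and has eigenvalues $-\frac12L(\phi\pm u)$ along the two circles. Its
horizontal part is
\begin{equation}\label{eq:hor}
Kg_D-\nabla^2_{g_D}s-\tfrac12(d\phi^2+du^2).
\end{equation}
From~\eqref{eq:sys} we get $Ls=-2U$, $Lw=-2(U-\Lambda)$ and $Lu=0$. So
$L\phi=-2\Lambda$ and both eigenvalues equal $\Lambda$. The $dz^2$-component
of~\eqref{eq:hor} is $-Q/\si$. By the equation for $f$, its trace is
$U-\frac12Ls+Lw=2\Lambda$.
\end{proof}

\subsection{Compactification}\label{ssec:comp}

Let $z_j$, $j\in\Z/2k$, be cyclically ordered points of $\p D$. Let $I_j$ be the
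open arc from $z_j$ to $z_{j+1}$, and give it the sign $\ep_j=(-1)^j$.
{\bf Corner coordinates} at $z_j$ are conformal coordinates $x,y\ge0$, obtained by
taking the square root of a half-plane coordinate, in which the positive arc is
$\{x=0\}$. Throughout, $h=-\p_r\si|_{\p D}$.

\begin{prop}\label{prop:comp}
Let $(\si,w,u,f)$ solve~\eqref{eq:sys} in $D$ with $\tau=1$. Assume:
\begin{itemize}
\item[(i)] $\si\in C^1(\ov D)$, $\si\asymp\de$, and $w\in C^0(\ov D)$;
\item[(ii)] near each point of $I_j$, $\nu$ is bounded and $u-\ep_js$ extends
continuously;
\item[(iii)] in corner coordinates $\nu$ is bounded, and $u-\log(x/y)$ tends to
$0$ at the origin;
\item[(iv)] there are constants $b$ and $c$ such that $f+\frac12|u|+\frac14s$
has boundary values $\log h+b\cos\theta+c$ on every $I_j$.
\end{itemize}
Then, after adding $2c$ to $\phi$ in~\eqref{eq:metric}, the pair $(g,w)$ extends
to a smooth solution of~\eqref{eq:sol} on $M_k$.
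\end{prop}

\begin{proof}
We work at a corner. At a point of an arc the argument is the same, with the
factors $y$ omitted and $u$ replaced by $\ep_ju$. Write $\si=xy\,e^{\hat s}$ and
$u=\log(x/y)+\hat u$, and put $a_\pm=\frac12(\hat s-w\pm\hat u)$. The
metric~\eqref{eq:metric} is then
$$
e^{2\nu}(dx^2+dy^2)+x^2e^{2a_+}dt_1^2+y^2e^{2a_-}dt_2^2 .
$$
Let $\Delta_{2n}$ be the Laplacian of $\R^n\times\R^n$, with radial variables
$x$ and $y$. The system becomes
\begin{gather*}
\Delta_6e^{\hat s}=-2we^{2\nu}e^{\hat s},\qquad
\Delta_4w+\nabla\hat s\cdot\nabla w=-2e^{2\nu}(w-1),\\
\Delta_4\hat u+\nabla\hat s\cdot\nabla\hat u=\hat s_y/y-\hat s_x/x,\\
-2\Delta\nu=2e^{2\nu}+\Delta\hat s+|\nabla a_+|^2+|\nabla a_-|^2
+2\p_xa_+/x+2\p_ya_-/y .
\end{gather*}
Condition (iv) says that $\nu-b\cos\theta-c$ equals $a_+$ on $\{x=0\}$ and $a_-$
on $\{y=0\}$. These values agree at the origin by (iii).

All unknowns are bounded, so the first three equations hold across the axes,
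which have codimension at least two. They give $\hat s,w,\hat u\in W^{2,p}$ for
all $p$. Here we use that a quotient such as $\hat s_x/x$ is an eigenvalue of a
Hessian. The Dirichlet problem for $\nu$ shows that $\nu$ is H\"older continuous.
So $\hat s,w,\hat u\in C^{2,\alpha}$. Subtracting an extension of the boundary
values and reflecting oddly, we find that $\nu$ is $C^{1,\alpha}$ on the closed
quadrant. With $\p=\frac12(\p_x-i\p_y)$, the second formula for $Q$ reads, in
these coordinates,
\begin{equation}\label{eq:Qcorner}
Q=e^{\hat s}\left(y\,\p(a_+-\nu)-ix\,\p(a_--\nu)\right)+O(xy).
\end{equation}

Return to the coordinate $z$. By~\eqref{eq:Qcorner}, $Q$ is continuous up to the
arcs and is $O(|z-z_j|^{-1/2})$ at the vertices. Moreover
$\operatorname{Im}(z^2Q)=\pm\frac12bh\sin\theta$ on the arcs, with a sign
independent of the arc. As $z^2Q$ vanishes to second order at $0$, its imaginary
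part is orthogonal to $\sin\theta$ on $\p D$. Since $h>0$ we get $b=0$, and then
$Q=0$.

Now~\eqref{eq:Qcorner} shows that the normal derivative of $\nu$ vanishes on both
axes. So the even extension of $\nu$ solves its equation, and by iterating the
Schauder estimates all unknowns are smooth and even in $x$ and $y$. The
identities $\nu=a_\pm+c$ on the axes say that the cone angles are $2\pi$ once the
constant is added to $\phi$. So $g$ and $w$ are smooth on $\R^2\times\R^2$.
Proposition~\ref{prop:red} gives~\eqref{eq:sol}.
\end{proof}

\section{Kasner solitons}\label{sec:kasner}

In this section $u=0$. We describe the Einstein solution, prove the a priori
estimate, and deduce Theorem~\ref{thm2}. Averages with respect to $m$ are denoted
by $\langle\cdot\rangle$.

\begin{defn}\label{def:kas}
A {\bf Kasner solution} is a smooth solution of~\eqref{eq:sys} in $D$ with $u=0$,
such that $\si\in C^2(\ov D)$, $w,f\in C^1(\ov D)$, $\si\asymp\de$,
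$\langle w\rangle=1$, and $f-\log h$ is constant on $\p D$. When $\tau=1$ it is a
{\bf Kasner soliton}. It is {\bf normalized} if it is even, $\int m=1$ and
$\nabla\si(0)=0$.
\end{defn}

For any solution with this regularity, $\si$ and $\Delta\si$ vanish on $\p D$, and
a computation in the coordinate $\log z$ gives
\begin{equation}\label{eq:Qbdry}
2z^2Q=h(1+\p_rf)-ih\,\p_\theta(f-\log h)\quad\text{on }\p D .
\end{equation}
For a Kasner solution the holomorphic function $z^2Q$ is therefore real on
$\p D$. It vanishes at $0$, so
\begin{equation}\label{eq:Q0}
Q=0\ \text{ in }D,\qquad \p_rf=-1\ \text{ on }\p D .
\end{equation}
When $\tau=0$, integration by parts shows that $w\equiv1$.

\subsection{The Einstein solution}\label{ssec:einstein}

The Schwarzschild--de Sitter metric with flat sections,
\begin{equation}\label{eq:SdS}
\frac{d\rho^2}{V}+4V\,d\theta^2+\rho^2(dt_1^2+dt_2^2),\qquad
V=\frac{1-\rho^3}{3\rho},\quad 0<\rho\le1,
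\end{equation}
has $\Ric=g$ and is smooth at $\rho=1$. Its base is conformal to $D$, with
$\rho^2\asymp\de$. Taking $w\equiv1$ and $\si$ a multiple of $\rho^2$, we obtain
a normalized Kasner solution for every $\tau$.

\begin{lem}\label{lem:unique}
This is the only normalized Kasner solution with $w$ constant.
\end{lem}

\begin{proof}
If $w\equiv1$, the equation $Q=0$ says that $e^{-2f}\si_{\bar z}$ is holomorphic.
This function vanishes at $0$ and is a real multiple of $z$ at each point of
$\p D$. So it is a real constant times $z$. It follows that $\si$ and $f$ are
radial. A radial solution is determined by $\si(0)$ and $f(0)$, and these can be
changed at will by scaling and by dilating $z$. The conditions $\si|_{\p D}=0$
and $\int m=1$ fix both parameters.
\end{proof}

\begin{lem}\label{lem:spec}
For this solution, the operator $-L$ on even invariant functions in
$W^{1,2}(S^3)$ has exactly one eigenvalue in $(0,2]$. It is simple and at most
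$15/8$.
\end{lem}

\begin{proof}
Put $x=\rho^3$. The measure $m$ is a multiple of $dx\,d\theta$, and the Rayleigh
quotient of $\psi(x)\cos n\theta$ is
$$
\int_0^1\left(3x(1-x)\psi'^2+\frac{3n^2x^{1/3}}{4(1-x)}\psi^2\right)dx
\bigg/\int_0^1\psi^2\,dx .
$$
For $n=0$ this is Legendre's problem, with eigenvalues $0,6,18,\dots$. So for
$n=1$ the second eigenvalue is at least $6$. The test function
$\psi=(1-x)^{1/2}$ shows that the first is at most
$2(\frac38+\frac9{16})=\frac{15}8$. For $n\ge2$ the potential is at least
$3x/(1-x)$. With this smaller potential the ground state is $1-x$, with
eigenvalue $3$.
\end{proof}

\subsection{The a priori estimate}\label{ssec:apriori}

\begin{prop}\label{prop:apriori}
There is a constant $C$ such that every normalized Kasner solution, for every
$\tau\in[0,1]$, satisfies $|w|+|f|+|\log(\si/\de)|\le C$.
\end{prop}

\begin{proof}
All constants will be independent of the solution and of $\tau$. We drop the
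condition $\int m=1$ and scale so that $f=\log h$ on $\p D$. We will see in
Step~5 that then $\int m\asymp1$, so this change is harmless. In Steps 1--4,
gradients and distances refer to $g_D$. By~\eqref{eq:Q0} and
Proposition~\ref{prop:red},
\begin{equation}\label{eq:hess}
\nabla^2s=(K-\Lambda)g_D-\tfrac12d\phi^2,\qquad
K-\Lambda=-U-\tfrac12|\nabla s|^2+\tfrac14|\nabla\phi|^2 .
\end{equation}

\smallskip\noindent{\it Step 1: the gradient of $w$.}
Let $X=|\nabla w|^2+2\tau(w-1)=-\Delta_gw$. Bochner's formula for $g$ and the
inequality $\Lambda\ge\tau$ give
$$
\tfrac12LX=|\nabla_g^2w|^2+(\Lambda-2\tau)|\nabla w|^2-2\tau^2(w-1)
\ge\tfrac14X^2-\tau X .
$$
The functions $X$ and $L\phi$ are bounded, and $\phi\to-\infty$ at $\p D$.
Applying the maximum principle to $X+\ep\phi$ and letting $\ep\to0$, we get
$X\le4\tau$. Thus
$$
|\nabla w|^2\le2\tau(3-w),\qquad w\le3 .
$$
Put $B=(4-w)^{1/2}$. Then $B\ge1$, $|\nabla B|\le1$, $|\nabla w|\le2B$,
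$|U|\le CB^2$ and $\langle B^2\rangle=3$.

\smallskip\noindent{\it Step 2: the boundary layer.}
Let $P=|\nabla s|$. By~\eqref{eq:hess} we have $|\nabla P|\le C(P^2+B^2)$, and
along a unit speed gradient line of $s$,
\begin{equation}\label{eq:ode}
P'=-\tfrac34P^2+\tfrac12Pw'+O(B^2).
\end{equation}
Fix a large constant $C_1$ and define
$$
N=\{P\ge C_1B\},\qquad\Omega=\{P\le C_1B\},\qquad\Gamma=N\cap\Omega .
$$
The set $N$ contains all points close to $\p D$, and $0\in\Omega$. On $N$ we have
$(1/P)'\ge\frac12$ and $(B/P)'>0$. So the gradient line through $q\in N$ meets
$\Gamma$ within length $1$ going forwards. Going backwards, it stays in $N$ and
tends to $\p D$ within length $2/P(q)$. By~\eqref{eq:ode}, the function
$\log P+\frac34s-\frac12w$ has derivative $O(B^2/P)$, so it changes by $O(1)$ along
this backward line. This function equals $\log(2|\si_z|e^{-f})$, which vanishes
on $\p D$. Hence
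\begin{equation}\label{eq:layer}
|\si_z|\asymp e^f\ \text{ on }N,\qquad
3\phi=B^2-4\log B+O(1)\ \text{ on }\Gamma .
\end{equation}

\smallskip\noindent{\it Step 3: geodesics.}
Since $\p_r\nu\to+\infty$ at $\p D$, the discs $\{r\le r_1\}$ with $r_1$ near $1$
are strictly convex, and radial retraction onto them does not increase length. So
shortest paths exist and stay in $D$.

We use the second variation as in~\cite{CZ}. Consider a geodesic from $p$ to $q$,
of length $l$, which minimizes among nearby paths. Then
$\int K\psi^2\le\int\psi'^2$ for $\psi$ vanishing at the ends. Insert
$K=\Lambda+\phi''+w''+\frac12\phi'^2$ and integrate by parts to obtain
\begin{equation}\label{eq:index}
\int\left(\Lambda+\tfrac14\phi'^2\right)\psi^2\le5\int\psi'^2+2\int\psi\psi'w' .
\end{equation}
If $w(p)=1$ and $l=20$, then $w'$ and $\Lambda-1$ are $O(\tau^{1/2})$ along the
geodesic. The choice $\psi(t)=\sin(\pi t/l)$ then contradicts~\eqref{eq:index}
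for $\tau\le\tau_0$, where $\tau_0>0$ is a fixed constant. So the diameter is
bounded when $\tau\le\tau_0$.

Next take $\psi(t)=\min\{1,t,l-t\}$, and put $\ov B=B(p)+B(q)$. The right side
of~\eqref{eq:index} is at most $C\ov B$. Therefore
\begin{equation}\label{eq:length}
\int\psi^2\phi'^2\le C\ov B,\qquad\text{and}\qquad
l\le C\ov B\ \text{ if }\tau\ge\tau_0 .
\end{equation}
For a shortest path, $l\le C\ov B$ thus holds for all $\tau$. Suppose that its
ends lie in $\Omega$. The bound on $\nabla P$ gives $|\nabla\phi|\le C\ov B$ within
distance $c/\ov B$ of the ends. On the remaining part
$\int\psi^{-2}\le C\ov B$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:phi}
|\phi(p)-\phi(q)|\le C\left(B(p)+B(q)\right)\quad\text{for }p,q\in\Omega .
\end{equation}

\smallskip\noindent{\it Step 4: the diameter.}
Let $\tau\ge\tau_0$. For $p,q\in\Gamma$, \eqref{eq:layer} and~\eqref{eq:phi} give
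$|B(p)^2-B(q)^2|\le C(B(p)+B(q))$. So $B$ has bounded oscillation on $\Gamma$, and
hence on $N$. Let $B_0=\inf_NB$. The function $\psi=(1-B^2/B_0^2)_+$ is supported
in $\Omega$, where $|\nabla\phi|\le CB$. Testing $L\phi=-2\Lambda$ against it gives
$$
2\tau_0(1-3/B_0^2)\le2\langle\Lambda\psi\rangle
=\langle\nabla\psi\cdot\nabla\phi\rangle\le C\langle B^2\rangle/B_0^2 .
$$
So $B\le C$ on $N$.

Fix $p$ with $w(p)=1$. By~\eqref{eq:length} there is a constant $R\ge1$ such that
$N$ lies within distance $R$ of $p$, and every geodesic loop at $p$ that minimizes
among nearby loops at $p$ has length at most $R$. We now adapt the proof that
shrinking solitons have finite fundamental group~\cite{Wy}.

Suppose that some point $q$ is at distance more than $10R$ from $p$. A circle
close to $\p D$ lies in $N$ and winds once around $q$. Cut it into short arcs and
join their ends to $p$. This produces a loop at $p$ of length at most $3R$ with
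winding number $j\ne0$ around $q$. Let $l_n$ be the infimum of the lengths of
loops at $p$ with winding number $nj$. If $l_n\le3R$, the infimum is attained away
from $q$, and so $l_n\le R$. Since $l_{n+1}\le l_n+l_1$, we get $l_n\le R$ for all
$n$. But loops of length at most $R$ avoid a neighbourhood of $q$ and have bounded
Euclidean length, so their winding numbers are bounded. This is a contradiction.

We conclude that, for all $\tau$, the diameter and $|w|$ are bounded and
$\Lambda\asymp1$. By~\eqref{eq:layer} and~\eqref{eq:phi}, $\si\asymp1$ on
$\Omega$. In particular $\max\si\le C$.

\smallskip\noindent{\it Step 5: the total mass.}
Let $J$ be the Jacobian of geodesic polar coordinates at $0$. Up to the cut locus,
\eqref{eq:hess} gives
$(\log\si J)''=-(J'/J)^2-\Lambda-\frac12\phi'^2\le0$. Both $|K|$ and $P$ are
bounded on a ball of definite radius around $0$, and the diameter is bounded.
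Hence $\si J\le C$, and $M=\int m\le C$.

From now on derivatives are Euclidean again. Fix a constant $\si_0>0$ with
$\si>\si_0$ on $\Omega$. For $t\le\si_0$ we have
$\int_{\si=t}|\nabla\si|=\int_{\si>t}mU\le CM$. On $N$ we have
$m\asymp\si^{1/2}|\nabla\si|^2$. The coarea formula gives
\begin{equation}\label{eq:area}
\int_{\si<t}m/\si\le CMt^{1/2},\qquad\text{hence}\qquad\int m/\si\le CM .
\end{equation}
By Step~1, $|\Delta f|\le Cm/\si$. By~\eqref{eq:Q0}, $\int\Delta f=-2\pi$. So
$M\asymp1$. It follows that $\int_{\p D}h=\int mU=\int m\Lambda\asymp1$.

\smallskip\noindent{\it Step 6: the conformal factor.}
There are no critical points of $\si$ in $\{\si\le\si_0\}$, so
$E=\{\si\ge\si_0\}$ is connected. It contains $0$. Outside $E$ we have
$|\Delta\si|\le C|\nabla\si|^2$, so $e^{C\si}$ and $e^{-C\si}$ are subharmonic
there. It follows that $\si\asymp H$, where $H$ equals $1$ on $E$, vanishes on
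$\p D$ and is harmonic in between. The capacity of $E$ in $D$ is therefore
comparable to $\int h\asymp1$. A continuum through $0$ of bounded capacity lies in
a fixed disc $\{r\le r_0\}$ with $r_0<1$. Harnack's inequality up to the boundary
and the minimum principle now give $H\asymp\de$. Thus $\si\asymp\de$ and
$h\asymp1$, and $f$ is bounded on $\p D$.

By~\eqref{eq:hess}, $Kg_D-\nabla^2_{g_D}s\ge c\,g_D$. The integrated Bochner
formula on the convex discs of Step~3 then gives the Poincar\'e inequality
$$
\int(\psi-\langle\psi\rangle)^2m\le C\int\si|\nabla\psi|^2 .
$$
Let $D_a$ and $D_{\sqrt a}$ be concentric Euclidean discs of radii $a$ and
$\sqrt a$. With a logarithmic cutoff for $\psi$ we obtain
$m(D_a)\,m(D\setminus D_{\sqrt a})\le C/\log(1/a)$. The second factor is bounded
below for small $a$, because $m\asymp|\nabla\si^{5/4}|^2$ near $\p D$ and
$\si\asymp\de$. Together with~\eqref{eq:area}, this shows that
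$\int_{D_a}|\Delta f|\to0$ uniformly as $a\to0$.

The Brezis--Merle inequality~\cite[Theorem~1]{BM} bounds
$\int\exp(2\pi|\Gg\psi|/\|\psi\|_{L^1})$ by an absolute constant. Apply it to the
restrictions of $\Delta f$ to small discs. It follows that $e^{|f|}$ is bounded in
every $L^p$. So $|\Delta f|\le C\de^{-1/2}e^{2f}$ is bounded in $L^{3/2}$, and $f$
is bounded.
\end{proof}

\subsection{Non-Einstein solutions}\label{ssec:degree}

Let $\Xx$ be the space of triples $(m,w,b)\in L^8(D)\times C^0(\ov D)\times\R$
with $m$ and $w$ even. Given such a triple and $\tau$, put $\si=\Gg(mU)$. Then
$\si/\de$ is H\"older continuous on $\ov D$. On the open set where $\si/\de>0$ on
$\ov D$ and $\int m>0$, define $T_\tau(m,w,b)=(\tilde m,\tilde w,\tilde b)$ by
\begin{equation}\label{eq:T}
\begin{gathered}
-\dv(\si\nabla\tilde w)=\tau m(w-\langle w\rangle),\qquad
\langle\tilde w\rangle=1,\\
f=\tfrac14\Gg\left(mU/\si+|\nabla\tilde w|^2\right)+\Pp(\log h+b\cos\theta),\\
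\tilde m=\frac{\si^{1/2}e^{2f-\tilde w}}{\int\si^{1/2}e^{2f-\tilde w}},\qquad
\tilde b=b+\si_z(0).
\end{gathered}
\end{equation}
Note that $\si_z(0)$ is real. The parameter $b$ serves to remove the M\"obius
invariance of the problem.

We have $m/\de\in L^{7/4}_\de\subset W^{-1,4}(S^3)$, so
$\tilde w\in W^{1,4}(S^3)$. By (L1) and (L2), $T_\tau$ is a $C^1$ map, and it is
compact on bounded sets where $\si/\de$ and $\int m$ are bounded below by a
positive constant.

\begin{lem}\label{lem:fixed}
The fixed points of $T_\tau$ have $b=0$ and correspond exactly to the normalized
Kasner solutions.
\end{lem}

\begin{proof}
A fixed point solves~\eqref{eq:sys} once a constant is added to $f$, and it is
smooth in $D$. Since $m/\de=O(\de^{-1/2})$ lies in $L^{7/2}_\de$, we get
$w\in C^{1,\alpha}(\ov D)$. Then $\Delta f=O(\de^{-1/2})$, and successively
$f\in C^\alpha$, $\si\in C^{2,\alpha}$, $f\in C^{1,\alpha}$ for some $\alpha>0$.
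By~\eqref{eq:Qbdry}, $\operatorname{Im}(z^2Q)=\frac12bh\sin\theta$. As in
Proposition~\ref{prop:comp}, this forces $b=0$. The converse is clear.
\end{proof}

The following proposition implies Theorem~\ref{thm2}.

\begin{prop}\label{prop:degree}
The fixed points of $T_1$ with $w$ nonconstant form a compact set, of fixed point
index $\pm2$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:apriori}, the fixed points of all the $T_\tau$ form a
compact subset of the open set in $[0,1]\times\Xx$ where these maps are defined.
So the total index does not depend on $\tau$. For $\tau=0$ the only fixed point is
the Einstein solution. We compute its index for $\tau=0$ and $\tau=1$.

At this solution the variation of $\tilde w$ is
$2\tau(-L)^{-1}(\dot w-\langle\dot w\rangle)$, which depends only on $\dot w$. So
the derivative of $T_\tau$ is block triangular. Its $(m,b)$-block is independent
of $\tau$.

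We claim that this block has no nonzero fixed vector $(\dot m,\dot b)$. Such a
vector gives a solution $(\dot\si,\dot f)$ of the linearized system, with the
regularity found in Lemma~\ref{lem:fixed}. The variation $\dot Q$ is holomorphic,
and~\eqref{eq:Qbdry} gives $\dot b=0$ and $\dot Q=0$. Hence the variation of
$e^{-2f}\si_{\bar z}$ is holomorphic. As in Lemma~\ref{lem:unique}, $\dot\si$ and
$\dot f$ are radial. The regular radial solutions of the linearized system are
spanned by $(\si,\frac14)$ and $(r\p_r\si,1+r\p_rf)$. The conditions
$\dot\si|_{\p D}=0$ and $\int\dot m=0$ exclude every nonzero combination, and the
claim follows.

The Einstein solution therefore has index $\iota=\pm1$ for $\tau=0$. For
$\tau=1$, Lemma~\ref{lem:spec} shows that the $w$-block has exactly one eigenvalue
greater than $1$, and none equal to $1$. This eigenvalue is algebraically simple,
because the block is symmetric in $L^2(m)$. So for $\tau=1$ the Einstein solution
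is isolated and has index $-\iota$. The other fixed points form a compact set of
index $2\iota$. By Lemma~\ref{lem:unique} they have $w$ nonconstant.
\end{proof}

\section{Solitons on connected sums}\label{sec:sums}

In this section $\tau=1$. We perturb $T_1$ by switching on a function $u$ that is
concentrated within distance about $1/k$ of $\p D$. The positions of the vertices
are additional unknowns. Put
$$
\eta=k^{-11/10}.
$$
The symbol $o(\cdot)$ refers to $k\to\infty$ and is uniform in all other data.

\subsection{Preliminaries on almost periodic Weyl metrics}\label{ssec:weyl}

Here $\si>0$ and $\zeta\in\R/\Z$ are flat coordinates on a half-cylinder. The
vertices are placed at
$$
\zeta_j=\frac{j+\frac12+\xi_j}{2k},
$$
where $\xi$ belongs to the space of $2k$-periodic sequences such that
\begin{equation}\label{eq:xi}
\xi_{-1-j}=-\xi_j,\qquad\sum_{j\bmod2k}\ep_j\xi_j=0 .
\end{equation}
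Let $\|\cdot\|$ be the root mean square over a period. Define
$$
(\Aa\xi)_j=\sum_{l\ge1}\frac{(-1)^l}{l}\left(\xi_{j+l}-2\xi_j+\xi_{j-l}\right).
$$
This operator multiplies $e^{ij\omega}$ by $-2\log|\cos(\omega/2)|$. The
frequencies $0$ and $\pi$ are excluded by~\eqref{eq:xi}, so $\Aa$ is an
automorphism of this space. We let $\xi$ vary in the compact convex set
$$
\Xi_k=\{\xi:\|\Aa\xi\|\le\eta\}.
$$

Put $e_j=\xi_{j+1}-\xi_j$ and expand
$e_j-e_{j-1}=\ep_j\sum_{0<|n|<k}\hat e_n\,e^{i\pi nj/k}$. The second difference
has symbol $-4\sin^2(\omega/2)$. Comparing this with the symbol of $\Aa$, we find
\begin{equation}\label{eq:strain}
\sum_n|\hat e_n|^2\log^2(2k/|n|)\le C\eta^2,\qquad
\|e_j-e_{j-1}\|\le C\eta,\qquad\max|e_j|\le Ck\eta .
\end{equation}
Since $k\eta=o(1)$, the $\zeta_j$ are increasing.

Let $\chi=\ep_j$ on $(\zeta_j,\zeta_{j+1})$. It has mean zero by~\eqref{eq:xi}.
Define
$$
u^0(\si,\zeta)=-\frac12\int_{-\infty}^\infty
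\frac{\chi(t)\,dt}{\sqrt{\si^2+(\zeta-t)^2}} .
$$
This is the Newtonian potential of a line charge in $\R^3$. So
$\dv(\si\nabla u^0)=0$, and $u^0$ has mean zero in $\zeta$ and tends to zero as
$\si\to\infty$. Near the $j$-th interval $u^0-\ep_j\log\si$ is smooth and even in
$\si$. In polar coordinates $\zeta-\zeta_j+i\si=Re^{i\vartheta}$, the same holds for
$u^0-\ep_j\log\tan(\vartheta/2)$ near $R=0$. We call its value there $\kappa^0_j$.
Evaluating the integral along $\zeta=\zeta_j$ gives
\begin{equation}\label{eq:kappa}
\ep_j\kappa^0_j=\sum_{l\ge1}(-1)^l
\log\frac{\zeta_{j+l}-\zeta_j}{\zeta_j-\zeta_{j-l}} .
\end{equation}

\begin{lem}\label{lem:kappa}
For $\xi\in\Xi_k$ we have $\|\ep\kappa^0-\Aa\xi\|=o(\eta)$.
\end{lem}

\begin{proof}
Let $A^+_l$ be the mean of $e_j,\dots,e_{j+l-1}$, and $A^-_l$ the mean of
$e_{j-1},\dots,e_{j-l}$, both viewed as sequences in $j$. Put
$E(x)=\log(1+x)-x$ and $r_l=E(A^+_l)-E(A^-_l)$. Let $\p$ be the forward difference
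in $l$. By~\eqref{eq:kappa} and summation by parts,
$$
4(\ep\kappa^0-\Aa\xi)=4\sum_{l\ge1}(-1)^lr_l
=r_2-3r_1+\sum_{l\ge1}(-1)^l\p^2r_l .
$$
By~\eqref{eq:strain}, $\|r_1\|+\|r_2\|\le Ck\eta^2$. We have the identities
$$
(l+1)\p A_l^+=e_{j+l}-A^+_l,\qquad
(l+2)\p^2A^+_l=e_{j+l+1}-e_{j+l}-2\p A^+_l ,
$$
and similar ones for $A^-_l$. Put $\lambda_l=\min\{1,k/l\}$. Since $e$ has mean
zero, these identities and~\eqref{eq:strain} give
$$
|A^\pm_l|\le Ck\eta\lambda_l,\quad|\p A^\pm_l|\le Ck\eta/l,\quad
\|\p A^\pm_l\|\le C\eta\lambda_l,\quad\|\p^2A^\pm_l\|\le C\eta/l .
$$
As $E'(0)=0$, it follows that $\|\p^2r_l\|\le Ck\eta^2\lambda_l/l$. The sum over
$l$ is at most $Ck\eta^2\log k=o(\eta)$.
\end{proof}

\begin{lem}\label{lem:decay}
We have $\si|u^0_\si|\le1$ and $\si|u^0_\zeta|\le1$. For $\si\ge1/k$,
$$
\si|\nabla u^0|\le C(k\si)^{-2}+C\eta\min\{\si^{-1/2},(\si\log k)^{-1}\}.
$$
\end{lem}

\begin{proof}
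The components of $\si\nabla u^0$ are the convolutions of $\chi$ with
$\frac12\si^2(\si^2+\zeta^2)^{-3/2}$ and
$\frac12\si\zeta(\si^2+\zeta^2)^{-3/2}$. Both kernels have $L^1$ norm $1$, and
their $i$-th derivatives in $\zeta$ have $L^1$ norm $O(\si^{-i})$.

Let $S$ be a primitive of $\chi$. Let $\ov S$ be the piecewise linear function
that agrees with $S$ at the midpoints of the intervals. Between the two midpoints
next to $\zeta_j$, the integral of $S-\ov S$ is
$-\ep_j(1+e_{j-1})(1+e_j)/16k^2$. By~\eqref{eq:strain} the partial sums of these
numbers over a period are $O(k^{-2})$. Hence $\chi=\ov S{}'+S_2''$ with $S_2$
periodic and $|S_2|\le Ck^{-2}$. The term $S_2''$ contributes $O((k\si)^{-2})$.

The increment of $\ov S$ between the same midpoints is $\ep_j(e_j-e_{j-1})/4k$.
So $\ov S{}'$ has $L^2$ norm $O(\eta)$, and it contributes $O(\eta\si^{-1/2})$ for
$\si\le1$. Summing the increments and using~\eqref{eq:strain}, we also get
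$$
\osc\ov S\le C\sum_n|\hat e_n|/|n|\le C\eta/\log k .
$$
So the same contribution is $O(\eta/(\si\log k))$ for all $\si$.
\end{proof}

Define $f^0$ by Weyl's equations
$$
f^0_\si=\tfrac14\si\left((u^0_\si)^2-(u^0_\zeta)^2\right),\qquad
f^0_\zeta=\tfrac12\si u^0_\si u^0_\zeta,\qquad
\lim_{\si\to\infty}f^0=0 .
$$
They are compatible, and Lemma~\ref{lem:decay} shows that the period around the
cylinder vanishes. They imply $-4\Delta f^0=|\nabla u^0|^2$. Integrating in $\si$,
and using $f^0_\si\ge-1/4\si$, we obtain
\begin{equation}\label{eq:f0}
|f^0|\le C(k\si)^{-4}+o(1)\ \text{ if }\si\ge1/k,\qquad
\si^{1/2}e^{2f^0}\le Ck^{-1/2}\ \text{ if }\si\le1/k .
\end{equation}

Insert the local forms of $u^0$ into Weyl's equations. Near the open intervals,
$f^0-\frac14\log\si$ is Lipschitz. Near a vertex,
$f^0-\frac14\log\si+\frac12\log R$ is Lipschitz. Moreover
$f^0+\frac12|u^0|+\frac14\log\si$ has a constant limit $c_j$ on the $j$-th
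interval, and $|c_j-c_{j-1}|=|\kappa^0_j|$. By Lemma~\ref{lem:kappa},
\begin{equation}\label{eq:cj}
\max_j|c_j-c_0|\le Ck\eta=o(1).
\end{equation}

\subsection{Transfer to the disc}\label{ssec:transfer}

By Proposition~\ref{prop:degree} there is a bounded open set $\Uu\subset\Xx$ with
the following properties. On $\ov\Uu$ the quantities $\si/\de$, $\int m$ and
$\osc w$ are bounded below by a positive constant. The map $T_1$ has no fixed
point on $\p\Uu$, and its index on $\Uu$ is $\pm2$. For a constant $C_2$ to be
fixed later, define the closed convex set
$$
\Cc_k=\{(m,w,b)\in\Xx:|m|\le C_2(\de^{1/2}+k^{-1/2})\}.
$$

Fix $(m,w,b)\in\ov\Uu\cap\Cc_k$ and $\xi\in\Xi_k$. In this subsection we divide
$\si=\Gg(mw)$ by $\int mw\asymp1$, so that $\int_{\p D}h=1$. Put
$$
Y=-\Big(\int_r^1\Delta\si\;r\,dr\Big)d\theta .
$$
On the annulus $r\ge\frac12$ the form $Y-*d\si$ is bounded and closed, and it has
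period $1$. So it equals $d\zeta$ for a Lipschitz map $\zeta$ to $\R/\Z$ with
$\zeta(1)=0$. On $\p D$ we have $d\zeta=h\,d\theta$. We define the vertices
$z_j\in\p D$ by $\zeta(z_j)=\zeta_j$.

We pull back functions from the half-cylinder by $(\si,\zeta)$ without changing
their names. For such a function put $\star d\psi=\psi_\zeta d\si-\psi_\si d\zeta$.
Then $d(\si\star du^0)=0$ and $-4\,d\star df^0=du^0\wedge\star du^0$ weakly, and
\begin{equation}\label{eq:star}
|{*d\psi}-\star d\psi|\le|Y|\left(|\psi_\si|+|\psi_\zeta|\right),\qquad
|Y|\le C\de(\de^{1/2}+k^{-1/2}).
\end{equation}
At each point of $\p D$ the map $(\si,\zeta)$ is differentiable, with nonzero
conformal differential. Fix a radial cutoff $\gamma$ equal to $0$ for
$r\le\frac12$ and to $1$ for $r\ge\frac34$.

\begin{lem}\label{lem:transfer}
There are even functions $u=\gamma u^0+v$ and $F=\gamma f^0+F_1$ on $D$ such that:
\begin{itemize}
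\item[(i)] $\dv(\si\nabla u)=0$ and $-4\Delta F=|\nabla u|^2$;
\item[(ii)] $v\in C^0(\ov D)$, $\sup|v|=o(\eta)$ and $\sup|F_1|=o(1)$;
\item[(iii)] $F+\frac12|u|+\frac14\log\si$ tends to $c_0$ on every arc $I_j$;
\item[(iv)] the numbers $\kappa_j=\kappa^0_j+v(z_j)$ have sum zero.
\end{itemize}
For fixed $k$, the $\kappa_j$ and $F\in C^0_{\rm loc}(D)$ depend continuously on
the data, and $F$ ranges in a precompact set.
\end{lem}

\begin{proof}
Put $\alpha=*d(\gamma u^0)-\gamma\star du^0$. The equation for $u$ is
$$
d(\si*dv)=-d(\si\alpha)-d\gamma\wedge\si\star du^0 .
$$
The last term has integral zero, because the closed form $\si\star du^0$ has
period zero. By Lemma~\ref{lem:decay}, $u^0$ and its gradient are $o(\eta)$ on the
support of $d\gamma$. The same lemma and~\eqref{eq:star} give
$$
|\alpha|\le Ck^{-1/2}(1+k\de)^{-3/2}+C\eta\min\{1,\de^{-1/2}/\log k\}+o(\eta).
$$
The first term has norm $O(k^{-1/2-2/q})$ in $L^q_\de$. For $q=16/5$ this is
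$O(k^{-9/8})=o(\eta)$. The other terms also have norm $o(\eta)$. So (L1) provides
a solution $v$ of mean zero with $\sup|v|=o(\eta)$. With $q=4$ it also gives
$\|\nabla v\|_{L^4_\de}=o(1)$. We add a constant to $v$ to arrange (iv). This
constant is $o(\eta)$ by Lemma~\ref{lem:kappa}, since $\Aa\xi$ is orthogonal to
$\ep$.

Next put $\beta=*d(\gamma f^0)-\gamma\star df^0$. The equation for $F$ is
$$
-d*dF_1=d\beta+d\gamma\wedge\star df^0
+\tfrac14\left(du\wedge*du-\gamma\,du^0\wedge\star du^0\right).
$$
By Lemma~\ref{lem:decay} and~\eqref{eq:star}, $\beta$ and
$d\gamma\wedge\star df^0$ are uniformly $o(1)$. The last term is bounded by
$$
o(1)\de^{-1}+C\de^{-1}|\nabla v|+|\nabla v|^2 .
$$
By (L2) the solution with zero boundary values is uniformly $o(1)$. We add to it
the Poisson extension of the function equal to $c_0-c_j+\frac12\ep_jv$ on $I_j$,
which is $o(1)$ by~\eqref{eq:cj}. This gives (iii), because $|u|=-\ep_ju$ near
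$I_j$.

Suppose that the data converge, with $k$ fixed. Then $\si$ converges in
$C^1(\ov D)$, $Y$ converges in $L^8$ on the annulus, and $\zeta$ converges
uniformly. So $\alpha$ and $\beta$ converge boundedly in measure. Continuity now
follows from (L1), (L2) and dominated convergence. Precompactness follows from (i)
and interior estimates.
\end{proof}

\subsection{Proof of Theorem~\ref{thm1}}\label{ssec:proof}

Define a map $\hat T$ on $(\ov\Uu\cap\Cc_k)\times\Xi_k$ as follows. Its components
in $\Xx$ are given by~\eqref{eq:T} with $\tau=1$, except that $f$ is replaced by
$f+F$ in the formula for $\tilde m$. Its last component is
$$
\tilde\xi=\xi-\Aa^{-1}(\ep\kappa).
$$
This makes sense, since $\ep\kappa$ satisfies~\eqref{eq:xi} by symmetry and
Lemma~\ref{lem:transfer}(iv).

By Lemmas~\ref{lem:kappa} and~\ref{lem:transfer}, $\|\Aa\tilde\xi\|=o(\eta)$. So
$\tilde\xi\in\Xi_k$ for large $k$. As soon as $\sup|F_1|\le1$, \eqref{eq:f0} gives
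$\tilde m\le C(\de^{1/2}+k^{-1/2})$, where $C$ depends on $\Uu$ but not on $C_2$.
We fix $C_2\ge C$ so large that also $T_1(\ov\Uu)\subset\Cc_k$ for all $k$. Then
for large $k$ the map $\hat T$ takes values in $\Cc_k\times\Xi_k$. It is continuous
and compact, by Lemma~\ref{lem:transfer} and the uniform bound on $\tilde m$.

By~\eqref{eq:f0}, $F\to0$ uniformly on compact subsets of $D$. So the
$\Xx$-component of $\hat T$ differs from $T_1$ by $o(1)$. On the other hand, the
norm of $T_1-\mathrm{id}$ has a positive lower bound on $\p\Uu$, because $T_1$ is
compact. Hence, for large $k$, the linear homotopy from $\hat T$ to $(T_1,0)$ has
no fixed point on $(\p\Uu\cap\Cc_k)\times\Xi_k$. The index of $(T_1,0)$ relative to
$\Cc_k\times\Xi_k$ equals the index of $T_1$ on $\Uu$, which is $\pm2$. Therefore
$\hat T$ has a fixed point.

At this fixed point all $\kappa_j$ vanish, and $(\si,w,u,f+F)$
solves~\eqref{eq:sys} once a constant is added to $f$. The solution is smooth in
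$D$ by elliptic regularity. We check the hypotheses of
Proposition~\ref{prop:comp}.

Condition (i) holds on $\ov\Uu$. Condition (iv) follows from~\eqref{eq:T} and
Lemma~\ref{lem:transfer}(iii). The local forms of $u^0$ and $f^0$ give (ii). They
also give $e^{2\nu}\asymp|z-z_j|^{-1}$ near $z_j$, which means that $\nu$ is
bounded in corner coordinates. Finally, $\si/\de$ is continuous and $(\si,\zeta)$
has a conformal differential at $z_j$. So
$\ep_j\log\tan(\vartheta/2)-\log(x/y)$ tends to zero at $z_j$, and
$u-\log(x/y)$ tends to $\kappa_j=0$. This is (iii).

We obtain a smooth solution of~\eqref{eq:sol} on $M_k$. Since the fixed point lies
in $\Uu$, the oscillation of $w$ is bounded above and below independently of $k$.
This proves Theorem~\ref{thm1}.

\smallskip
For Corollary~\ref{cor1}, take $k\ge\max\{k_0,3\}$. The soliton is not Einstein,
because $w$ is not constant. It is not a Riemannian product, because $M_k$ is
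simply connected and differs from $S^2\times S^2$. It is therefore not symmetric.
It is not K\"ahler for either orientation, because a compact K\"ahler shrinking
soliton of this dimension is a del Pezzo surface and has $b_+=1$, whereas
$b_\pm(M_k)=k-1$. By Berger's classification its holonomy is $SO(4)$. The
manifolds $M_k$ are distinguished by their second Betti numbers.

\end{document}
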